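\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Loss of Regularity for Elliptic Systems on Convex Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Full elliptic regularity on convex domains is shown to fail for symmetric positive definite systems with constant coefficients. For every convex polytope in $\R^n$, $n\geq3$, and every $m\geq1$, there is such a system of order $2m$ whose Dirichlet problem, with a smooth load, has a solution outside $H^{m+1}$. On cubes, simplices and all other simple polytopes, the critical Sobolev index is exactly $m+n/(2n-2)$. For second order systems it is $7/4$ on the three-dimensional cube, and solutions can be unbounded on the four-dimensional cube. Among pointed convex cones, only the ellipsoidal ones keep full regularity at the vertex for all systems. The examples are obtained by decoupling a Stokes-type system with a generalized Helmholtz decomposition.
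\end{abstract}

\section{Introduction}

We shall show that convexity of the domain does not imply full regularity for symmetric elliptic systems with constant coefficients, and determine how much regularity is lost on cubes and simplices.

Chen and Huang \cite{ChenHuang} used generalized Helmholtz decompositions to reduce high order elliptic problems to Poisson-type and Stokes-type systems for vector and tensor fields; see also \cite{Gallistl,CuiHuang}. The superconvergence of their discretizations rests on a duality estimate with a factor $h^\delta$, where $\delta\in(1/2,1]$ is a regularity index of the domain. For one second order equation, $\delta=1$ on every convex domain by Kadlec's theorem \cite{Kadlec,Grisvard}. A general decoupling framework produces general systems, and one would like to know whether Kadlec's theorem holds for them.

Let $\V$ be a finite-dimensional complex inner product space and $m\geq1$. By a \emph{system} we mean a constant Hermitian positive definite operator $A$ on the $\V$-valued symmetric $m$-tensors, together with
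\[
a(u,v):=(A\nabla^mu,\nabla^mv),\qquad L:=(-1)^m\div^mA\nabla^m .
\]
Given $f\in H^{1-m}(\Omega;\V)$, the Dirichlet problem is to find $u\in H_0^m(\Omega;\V)$ such that
\begin{equation}\label{eq:problem}
a(u,v)=\langle f,v\rangle\quad\forall~v\in H_0^m(\Omega;\V).
\end{equation}
Separating real and imaginary parts turns $A$ into a real symmetric positive definite tensor, so all results hold equally for real systems. A convex polytope in $\R^n$ is \emph{simple} if exactly $n$ facets meet at each vertex. Set
\[
s_n:=\frac{n}{2(n-1)}=\frac12+\frac1{2(n-1)}.
\]

\begin{theorem}\label{thm:main}
Let $m\geq1$, $n\geq3$, and let $\Omega\subset\R^n$ be a bounded convex polytope.
\begin{enumerate}
\item[(a)] There are a system and $f\in C_0^\infty(\Omega;\V)$ such that $u\notin H^{m+1}(\Omega;\V)$.
\item[(b)] Let $\Omega$ be simple. If $0\leq s<s_n$, every system satisfies $\|u\|_{m+s}\leq C\|f\|_{1-m}$, with $C$ independent of $f$. If $s>s_n$, there are a system and $f\in C_0^\infty(\Omega;\V)$ such that $u\notin H^{m+s}(\Omega;\V)$.
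\item[(c)] If $\Omega$ is simple and $n\geq4$, there are a system and $f\in C_0^\infty(\Omega;\V)$ such that $\nabla^{m-1}u$ is unbounded.
\end{enumerate}
\end{theorem}

The loss occurs at the vertices. Let $K\subset\R^n$ be an open convex cone which is pointed, i.e., its closure contains no line. We call $\sigma$, with $\Re\sigma>0$, a \emph{singular exponent} of a system on $K$ if $Lu=0$ has a nonzero solution with zero Dirichlet data that is homogeneous of degree $\sigma+m-n/2$; see Section~\ref{sec:background}. Such a solution has $\|\nabla^mu\|_{L^2(K\cap B_r)}=c\,r^{\Re\sigma}$, so $\Re\sigma<1$ rules out $H^{m+1}$ regularity. Define
\[
s(K):=\inf\{\Re\sigma:\ \sigma\text{ is a singular exponent of some system of order $2m$ on }K\}.
\]
This number is invariant under invertible linear maps. We call $K$ \emph{simplicial} if it is the image of $(0,\infty)^n$ under such a map, and \emph{ellipsoidal} if it is the image of a circular cone.

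\begin{theorem}\label{thm:cones}
Let $m\geq1$, $n\geq3$, and let $K\subset\R^n$ be a pointed open convex cone. Then $s(K)\leq1$, with equality if and only if $K$ is ellipsoidal. In that case every singular exponent has $\Re\sigma>1$. If $K$ is simplicial, then $s(K)=s_n$.
\end{theorem}

Table~\ref{table} lists the resulting indices for second order systems.

\begin{table}[htbp]
\centering
\caption{The critical Sobolev index $1+s(K)$ at a vertex for $m=1$.}\label{table}
\medskip
\begin{tabular}{|l|c|c|}
\hline
Pointed convex cone & Index & Refs.\\ \hline
plane sector & $2$ & \cite[Chapter 8]{KMR}\\ \hline\hline
ellipsoidal, $n\geq3$ & $2$ & Sections \ref{sec:upper}, \ref{sec:circular}\\
not ellipsoidal, $n\geq3$ & $<2$ & Section \ref{sec:upper}\\
corner of a cube or tetrahedron in $\R^3$ & $7/4$ & Sections \ref{sec:upper}, \ref{sec:orthant}\\
simplicial in $\R^n$ & $\frac32+\frac1{2(n-1)}$ & Sections \ref{sec:upper}, \ref{sec:orthant}\\ \hline
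\end{tabular}
\end{table}

For $m=1$ our examples have the energy
\begin{equation}\label{eq:introenergy}
\varepsilon\sum_{j=1}^J\|\nabla u_j\|_0^2+\sum_{i,j=1}^JB_{ij}(\div u_j,\div u_i),
\end{equation}
where $B$ is positive definite and each vector field $u_j$ takes values in a complex hyperplane $\zeta_j^\perp$. The construction has three steps.
\begin{itemize}
\item On a cross-section of the cone, the divergence of homogeneous $\zeta^\perp$-valued fields yields a Helmholtz decomposition with a one-dimensional remainder. As $\varepsilon\to0$, \eqref{eq:introenergy} decouples into $J$ Stokes-type equations and one $J\times J$ matrix equation. Zeros of the determinant of this matrix are limits of singular exponents.
\item If there are no such zeros on the line $\Re\sigma=s$, convex duality gives a pluriharmonic function within distance $\pi/(4s)$ of $\zeta\mapsto\inf_{x\in K}\arg(x\cdot\zeta)$.
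\item That distance is at least $\pi/4$, with equality only for ellipsoidal cones. For simplicial cones it is at least $\pi(n-1)/(2n)$.
\end{itemize}
The matching positive results come from testing the equation with a fractional power of $\partial_1\cdots\partial_n$ applied to $u$ on the orthant, and with the wave operator applied to $u$ on the circular cone.

The earlier results on convex domains that we know of are positive. They cover real scalar operators and symmetric second order systems on polygons \cite[Chapter 8]{KMR}, the Stokes system on polygons and polyhedra \cite{KelloggOsborn,DaugeStokes}, and the Lam\'e and biharmonic operators on polyhedra \cite{KMR,MR}. On arbitrary convex domains, the Hessian of a clamped biharmonic function is bounded \cite{MM}, and the Stokes system with certain Neumann conditions is $H^2$-regular \cite{Tolksdorf}. For $n\geq3$ these results use the particular form of the operator. The general bound available for symmetric systems is $\Re\sigma>1/2$, due to Kozlov and Maz'ya \cite{KM,KMR}, which holds on Lipschitz graph cones without convexity. Since $s_n\to1/2$, convexity does not improve it by any amount independent of the dimension. The classical examples of unbounded energy solutions use discontinuous coefficients \cite{DeGiorgi} or nonconvex cones \cite{MN}. We are not aware of an earlier counterexample to $H^{m+1}$ regularity for \eqref{eq:problem} on a convex domain.

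The paper proceeds as follows. Section~2 gives the Helmholtz decomposition. In Section~3 we decouple the Stokes-type system and bound $s(K)$ from above. The lower bounds are proved in Section~4. In Section~5 we pass to polytopes and finite element methods. We write $\alpha\lesssim\beta$ for $\alpha\leq C\beta$, where $C$ may depend on the system, the domain and any fixed solution, but not on a radius $r$ or a step size $h$. The dot product on $\C^n$ is bilinear, $(\cdot,\cdot)$ is linear in its first argument, and complex powers are principal.

\section{Generalized Helmholtz Decompositions on Cones}

In this section we restrict homogeneous fields to a cross-section of the cone and compute the range of the divergence.

\subsection{Background on corner singularities}\label{sec:background}
Let $K\subset\R^n$, $n\geq2$, be a pointed open convex cone. After a rotation,
\[
K=\{r\hat y:\ r>0,\ y\in S\},\qquad \hat y:=(y,1),
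\]
where $S\subset\R^{n-1}$ is bounded, open and convex. A function $u$ that is homogeneous of degree $\lambda\in\C$ is determined by its section $U(y):=u(\hat y)$. The section of $\nabla u$ is $(\nabla_yU,\ \lambda U-y\cdot\nabla_yU)$. If a vector field of degree $\lambda$ has section $V=(V',V_n)$, then its divergence has section
\begin{equation}\label{eq:div}
\div_y(V'-yV_n)+(\lambda+n-1)V_n .
\end{equation}
The last term vanishes for $\lambda=1-n$. Hence we can integrate by parts on $S$ with respect to all $n$ variables whenever the integrand has degree $-n$.

For $U\in H_0^m(S;\V)$ and $\sigma\in\C$, let $u$ be the extension of degree $\sigma+m-n/2$, and let $\nabla^m_\sigma U$ be the section of $\nabla^mu$. Define
\[
a_\sigma(U,V):=(A\nabla^m_\sigma U,\nabla^m_{-\bar\sigma}V)_S .
\]
This form is a polynomial in $\sigma$. By \eqref{eq:div}, $Lu=0$ in $K$ if and only if
\begin{equation}\label{eq:pencil}
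a_\sigma(U,V)=0\quad\forall~V\in H_0^m(S;\V).
\end{equation}
We call $\sigma$ an \emph{exponent} if \eqref{eq:pencil} has a solution $U\neq0$ in $H_0^m(S;\V)$, and a singular exponent if also $\Re\sigma>0$.

We recall two standard facts \cite{Dauge,KMR}. First, $a_0$ is coercive and $\nabla^m_\sigma-\nabla^m_0$ has order $m-1$. Thus $a_\sigma$ defines a Fredholm operator of index zero. Since $a_\sigma(U,V)=\overline{a_{-\bar\sigma}(V,U)}$, the set of exponents is invariant under $\sigma\mapsto-\bar\sigma$.

Second, for real $t$ the norm $\|\nabla^m_{it}U\|_0$ is uniformly equivalent to $\sum_{k=0}^m|t|^k\|\nabla_y^{m-k}U\|_0$. Consequently $a_\sigma$ is coercive for $\Re\sigma=0$. It is also coercive for $|\Re\sigma|\leq1$ and $|\Im\sigma|\geq t_0$, where $t_0$ depends on $A$ only through its extreme eigenvalues.

\subsection{Helmholtz decomposition for fields in a complex hyperplane}
Introduce the open convex set and the angle function
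\begin{equation}\label{eq:tube}
T:=\{\zeta\in\C^n:\ \Re(x\cdot\zeta)>0\ \ \forall~x\in\overline K\setminus\{0\}\},\qquad
\theta(\zeta):=\min_{x\in\overline K\setminus\{0\}}\arg(x\cdot\zeta).
\end{equation}
For $\zeta\in T$ let
\[
\zeta^\perp:=\{v\in\C^n: v\cdot\bar\zeta=0\},\qquad
\V_\zeta:=\zeta^\perp\otimes(\C^n)^{\otimes(m-1)},\qquad
p^\sigma_\zeta(y):=(\hat y\cdot\zeta)^{\sigma-n/2}.
\]
For $U\in H_0^m(S;\V_\zeta)$ with extension $u$ of degree $\sigma+m-n/2$, denote by $D_\sigma U$ the section of
$\div^mu=\sum\partial_{k_1}\cdots\partial_{k_m}u_{k_1\cdots k_m}$.

\begin{lemma}\label{lem:helmholtz}
Let $\zeta\in T$. For every $\sigma\in\C$,
\begin{equation}\label{eq:orth}
(D_\sigma U,p_\zeta^{-\bar\sigma})_S=0\quad\forall~U\in H_0^m(S;\V_\zeta).
\end{equation}
Moreover, we have the orthogonal Helmholtz decomposition
\begin{equation}\label{eq:helmholtz}
L^2(S)=D_0H_0^m(S;\V_\zeta)\oplus^\perp\C\,p_\zeta^0 .
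\end{equation}
\end{lemma}
\begin{proof}
We use that $\div_y$ maps $H_0^k(S;\C^{n-1})$ onto the functions of mean zero in $H_0^{k-1}(S)$, for $k\geq1$ \cite{CostabelMcIntosh}.

Let $m=1$ and $\ell(y):=\hat y\cdot\bar\zeta$, which has positive real part on $\overline S$. For a $\zeta^\perp$-valued $U$ put $W:=U'-yU_n$. Then $U=(W,0)+U_n\hat y$ and $U_n=-W\cdot\nabla\ell/\ell$. Thus $U\mapsto W$ is an isomorphism onto $H_0^1(S;\C^{n-1})$. By \eqref{eq:div},
\[
D_\sigma U=\div_yW-(\sigma+n/2)\frac{W\cdot\nabla\ell}{\ell}
=\ell^{\sigma+n/2}\div_y(\ell^{-\sigma-n/2}W).
\]
Since $\ell^{-\sigma-n/2}$ is the conjugate of $p_\zeta^{-\bar\sigma}$, both assertions follow.

For $m>1$, the divergences in the last $m-1$ indices map $H_0^m(S;\V_\zeta)$ into $H_0^1(S;\zeta^\perp)$. This gives \eqref{eq:orth}. When $\sigma=0$, each of these divergences has the form \eqref{eq:div} with $\lambda+n-1>0$. It is therefore surjective from $H_0^k$ to $H_0^{k-1}$: choose $V_n$ to match the mean value, and then choose $V'-yV_n$. Hence \eqref{eq:helmholtz} follows from the case $m=1$.
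\end{proof}

The remainder $\C p_\zeta^0$ plays the part of the space of harmonic forms in the decompositions of \cite{ChenHuang}.

\section{A Stokes-Type Formulation and Its Decomposition}

In this section we reduce the construction of singular exponents to linear algebra, and then to a problem on holomorphic functions.

\subsection{Decoupled formulation}
Take $\zeta_1,\dots,\zeta_J\in T$, a Hermitian positive definite $J\times J$ matrix $C$, and $B:=C^{-1}$. On $\V:=\V_{\zeta_1}\times\dots\times\V_{\zeta_J}$ consider
\begin{equation}\label{eq:example}
a^\varepsilon(u,v):=\varepsilon\sum_j(\nabla^mu_j,\nabla^mv_j)+\sum_{i,j}B_{ij}(\div^mu_j,\div^mv_i).
\end{equation}
For each $\varepsilon>0$ this is a system in the sense of the introduction. Define
\[
G_\sigma(\zeta,\zeta'):=(p_\zeta^\sigma,p_{\zeta'}^{-\bar\sigma})_S,\qquad
M(\sigma):=\big(C_{ij}\,G_\sigma(\zeta_j,\zeta_i)\big)_{i,j=1}^J .
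\]

\begin{theorem}\label{thm:decouple}
Assume $\det M(\sigma_0)=0$. Then every neighborhood of $\sigma_0$ contains an exponent of \eqref{eq:example} for all sufficiently small $\varepsilon>0$.
\end{theorem}
\begin{proof}
Write $p_j^\sigma:=p^\sigma_{\zeta_j}$. Given $\phi\in H^{-m}(S;\V)$, $g\in L^2(S)^J$ and $b\in\C^J$, consider the unfolded formulation: find $(U,q,c)\in H_0^m(S;\V)\times L^2(S)^J\times\C^J$ such that, for $1\leq i\leq J$,
\begin{align}
(\nabla^m_\sigma U_i,\nabla^m_{-\bar\sigma}V)_S+(q_i,D_{-\bar\sigma}V)_S&=\langle\phi_i,V\rangle\quad\forall~V\in H_0^m(S;\V_{\zeta_i}),\label{eq:unfold1}\\
D_\sigma U_i-\sum_jC_{ij}(c_jp_j^\sigma+\varepsilon q_j)&=g_i,\label{eq:unfold2}\\
\int_Sq_i/p_i^\sigma\dd y&=b_i.\label{eq:unfold3}
\end{align}
The left-hand sides define an operator $P_\varepsilon(\sigma)$, which is entire in $\sigma$ and affine in $\varepsilon$.

Let $\varepsilon=0$. Testing \eqref{eq:unfold2} with $p_i^{-\bar\sigma}$ and using \eqref{eq:orth}, we get
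\begin{equation}\label{eq:finite}
-(M(\sigma)c)_i=(g_i,p_i^{-\bar\sigma})_S .
\end{equation}
Hence $P_0(\sigma_0)$ is not surjective.

On the other hand, $M(0)$ is positive definite, since its quadratic form at $c$ is the integral of the quadratic form of $C$ at $(c_jp_j^0)_j$. So for $\sigma=0$, equation \eqref{eq:finite} determines $c$. Then \eqref{eq:unfold1}--\eqref{eq:unfold2} are $J$ separate Stokes-type problems with a coercive leading form. By \eqref{eq:helmholtz} and \eqref{eq:finite}, each constraint operator has closed range and its datum lies in that range. The standard saddle point theory \cite{BBF} gives a unique $U_i$, and a $q_i$ that is unique up to a multiple of $p_i^0$. This multiple is fixed by \eqref{eq:unfold3}. Thus $P_0(0)$ is invertible.

The difference $P_0(\sigma)-P_0(0)$ consists of lower order terms and terms of finite rank, so it is compact. By the analytic Fredholm theorem, $P_0(\sigma)$ is invertible outside a discrete set. Choose an arbitrarily small closed disc centered at $\sigma_0$ on whose boundary $P_0$ is invertible. For small $\varepsilon$, the operators $P_\varepsilon(\sigma)$ are Fredholm of index zero on the disc, and have uniformly bounded inverses on its boundary.

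Suppose they were invertible on the whole disc for a sequence $\varepsilon\to0$. The maximum principle would then bound $P_\varepsilon(\sigma_0)^{-1}$ uniformly, and $P_0(\sigma_0)$ would be invertible. Therefore, for each small $\varepsilon>0$, there is $\sigma$ in the disc such that $P_\varepsilon(\sigma)$ has a null vector $(U,q,c)\neq0$.

By \eqref{eq:unfold2}, $\sum_jB_{ij}D_\sigma U_j=c_ip_i^\sigma+\varepsilon q_i$. Multiply \eqref{eq:unfold1} by $\varepsilon$ and apply \eqref{eq:orth} with $-\bar\sigma$ in place of $\sigma$. We find that $U$ solves \eqref{eq:pencil} for the system \eqref{eq:example}. Finally $U\neq0$, for otherwise $c_ip_i^\sigma+\varepsilon q_i=0$, and \eqref{eq:unfold3} gives $c=0$ and $q=0$.
\end{proof}

\subsection{A dual formulation}
We now let the points $\zeta_j$ and the matrix $C$ vary. The separation argument in Step~2 below comes from the theory of diagonally stable matrices \cite{BBP,Kraaijevanger}.

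\begin{theorem}\label{thm:dual}
Let $s$ be a real number with $0<s\leq s(K)$. Then there is a holomorphic function $F$ on $T$ such that
\begin{equation}\label{eq:F}
\zeta\cdot\nabla F(\zeta)=1,\qquad|\Im F(\zeta)-\theta(\zeta)|\leq\frac{\pi}{4s}\quad\forall~\zeta\in T.
\end{equation}
\end{theorem}
\begin{proof}
Assume first that $s<s(K)$. Fix $\eta\in(0,1)$ and a bounded open convex set $O$ with $e_n\in O$ and $\overline O\subset T$.

\emph{Step 1. Choice of $\sigma$.} For $\sigma=s+it$ and $\varphi(y):=\arg(\hat y\cdot\zeta)$, we have
\[
G_\sigma(\zeta,\zeta)=\int_S|\hat y\cdot\zeta|^{-n}e^{-2t\varphi(y)}e^{2is\varphi(y)}\dd y .
\]
For each $\kappa>0$, the set $\{\varphi<\theta(\zeta)+\kappa\}$ has measure bounded below, uniformly in $\zeta\in\overline O$. Hence the set $\{\varphi>\theta(\zeta)+2\kappa\}$ carries only a fraction $O(e^{-2t\kappa})$ of the positive weight $|\hat y\cdot\zeta|^{-n}e^{-2t\varphi}$ as $t\to+\infty$. We fix $t$ so large that, with $G:=G_\sigma$,
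\begin{equation}\label{eq:diag}
G(\zeta,\zeta)\neq0,\qquad\big|\arg\big(e^{-2is\theta(\zeta)}G(\zeta,\zeta)\big)\big|\leq\eta\quad\forall~\zeta\in\overline O.
\end{equation}
Since $0<s<s(K)$, Theorem~\ref{thm:decouple} shows that $M(\sigma)$ is invertible for all choices of the points and of $C$.

\emph{Step 2. Separation.} Let $Z=\{\zeta_1,\dots,\zeta_J\}\subset O$. As $C$ ranges over the positive definite matrices, the vectors of column sums of $M(\sigma)$ form a convex subset of $\C^J$ that does not contain $0$. So there is a nonzero function $\rho:Z\to\C$ such that $\Re\sum_{i,j}\rho(\zeta_j)C_{ij}G(\zeta_j,\zeta_i)\geq0$ for all these $C$. Letting $C_{ij}\to\bar c_ic_j$, we obtain
\begin{equation}\label{eq:accretive}
\Re\Big(\sum_jc_j\rho(\zeta_j)p^\sigma_{\zeta_j},\ \sum_jc_jp^{-\bar\sigma}_{\zeta_j}\Big)_S\geq0\quad\forall~c\in\C^J.
\end{equation}
The $2\times2$ principal minors of this Hermitian form give
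\[
\big|\rho(\zeta)G(\zeta,\zeta')+\overline{\rho(\zeta')G(\zeta',\zeta)}\big|^2
\leq4\,|\rho(\zeta)\rho(\zeta')G(\zeta,\zeta)G(\zeta',\zeta')|\quad\forall~\zeta,\zeta'\in Z.
\]
By \eqref{eq:diag} and continuity, there is $r_0>0$ such that $|G(\zeta,\zeta')|$ is bounded above and away from zero for $\zeta,\zeta'\in\overline O$ with $|\zeta-\zeta'|\leq r_0$. For such pairs the last inequality implies $|\rho(\zeta)|\leq C_1|\rho(\zeta')|$, with $C_1$ independent of $Z$.

Consider only those $Z$ that contain a fixed finite $r_0/3$-net of the connected set $O$. Chaining along the net and rescaling $\rho$, we get $C_2^{-1}\leq|\rho|\leq C_2$ on $Z$, with $C_2$ independent of $Z$. By Tychonoff's theorem there is a single function $\rho$ on $O$ which obeys these bounds and satisfies \eqref{eq:accretive} for every finite subset of $O$.

\emph{Step 3. The function $\rho$ is holomorphic.} Let $\nu_k$ be finitely supported complex measures on $O$ with uniformly bounded total variation. We claim that
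\begin{equation}\label{eq:relation}
\int p_\zeta^{-\bar\sigma}\dd\nu_k(\zeta)\to0\text{ in }L^2(S)\quad\Longrightarrow\quad
\int\rho(\zeta)G(\zeta,\zeta')\dd\nu_k(\zeta)\to0\quad\forall~\zeta'\in O.
\end{equation}
Indeed, $\int\rho(\zeta)p_\zeta^\sigma\dd\nu_k$ is bounded in $L^2(S)$. Let $\beta$ be a limit point of the bounded sequence on the right of \eqref{eq:relation}. Apply \eqref{eq:accretive} to the coefficients of $\nu_k+z\delta_{\zeta'}$ and pass to the limit. This gives
\[
\Re(\bar z\beta)+|z|^2\Re\big(\rho(\zeta')G(\zeta',\zeta')\big)\geq0\quad\forall~z\in\C,
\]
so $\beta=0$, as claimed.

The map $\zeta\mapsto p_\zeta^{-\bar\sigma}\in L^2(S)$ is holomorphic. Taking $\nu_k=\delta_{\zeta_k}-\delta_\zeta$ with $\zeta_k\to\zeta$ shows that $\rho\,G(\cdot,\zeta')$ is continuous. Taking for $\nu_k$ the Riemann sums of contour integrals over small triangles in complex lines shows, by Morera's theorem, that it is holomorphic. As $G(\cdot,\zeta')\neq0$ near $\zeta'$, the function $\rho$ is holomorphic on $O$. Finally, the choice $\nu_k=\delta_{r\zeta}-r^{-\bar\sigma-n/2}\delta_\zeta$ and $\zeta'=\zeta$ yields
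\[
\rho(r\zeta)=r^{-2s}\rho(\zeta)\quad\text{for real $r$ near $1$}.
\]

\emph{Step 4. Passage to the limit.} Since $O$ is convex and $\rho$ has no zeros, $F:=-(2s)^{-1}\log\rho$ is holomorphic on $O$. It satisfies $\zeta\cdot\nabla F=1$. By \eqref{eq:accretive} for a single point, $\Re(\rho(\zeta)G(\zeta,\zeta))\geq0$. In view of \eqref{eq:diag} and the connectedness of $O$, we can choose the branch of the logarithm so that
\[
|\Im F-\theta|\leq\frac{\pi/2+\eta}{2s}\quad\text{on }O.
\]
Subtract a real constant so that $\Re F(e_n)=0$. Let $O$ exhaust $T$ and $\eta\to0$. The functions $F$ have uniformly bounded imaginary parts, so a subsequence converges locally uniformly to a solution of \eqref{eq:F}. The case $s=s(K)$ follows by one more limit of this kind.
\end{proof}

\subsection{Upper bounds for the singular exponents}\label{sec:upper}

\begin{corollary}\label{cor:simplex}
If $K$ is simplicial, then $s(K)\leq s_n$.
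\end{corollary}
\begin{proof}
The statement of Theorem~\ref{thm:dual} is invariant under linear changes of variables, so take $K=(0,\infty)^n$. Then $T=\{\Re\zeta_j>0\ \forall j\}$ and $\theta(\zeta)=\min_j\arg\zeta_j$. Let $s$ and $F$ be as in Theorem~\ref{thm:dual}, and put $\kappa:=\pi/(4s)$.

The function $\Im F(e^{z_1},\dots,e^{z_n})$ is bounded and pluriharmonic on $\{|\Im z_j|<\pi/2\}$. Average it over real translations in $[-R,R]^n$, and let $R\to\infty$ along a subsequence. The limit is pluriharmonic and independent of $\Re z$. Hence it is an affine function $H$ of $\varphi=\Im z$, and
\[
|H(\varphi)-\min_j\varphi_j|\leq\kappa\quad\forall~\varphi\in[-\pi/2,\pi/2]^n.
\]
With $\one:=(1,\dots,1)$, we conclude that
\[
-\frac\pi2+\kappa\geq\frac1n\sum_{j=1}^nH\Big(\frac\pi2\one-\pi e_j\Big)
=\frac{n-1}nH\Big(\frac\pi2\one\Big)+\frac1nH\Big(-\frac\pi2\one\Big)\geq\frac\pi2-\frac\pi n-\kappa .
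\]
Thus $\kappa\geq\pi(n-1)/(2n)$, i.e., $s\leq s_n$.
\end{proof}

\begin{corollary}\label{cor:ellipsoid}
We have $s(K)\leq1$. If $s(K)=1$, then $K$ is ellipsoidal.
\end{corollary}
\begin{proof}
Let $s$ and $F$ be as in Theorem~\ref{thm:dual}, and $\kappa:=\pi/(4s)$. For $\xi\in\R^{n-1}\setminus\{0\}$, let $[\alpha,\beta]=[\alpha(\xi),\beta(\xi)]$ be the range of $y\cdot\xi$ on $\overline S$. On $\C\setminus[\alpha,\beta]$ define
\[
R(z):=\sqrt{(z-\alpha)(z-\beta)},\qquad \zeta(z):=\frac{(-\xi,z)}{R(z)},\qquad w(z):=\frac{z-\alpha}{R(z)},
\]
using the branch with $R(z)/z\to1$ at infinity. Since $w^2=(z-\alpha)/(z-\beta)\notin(-\infty,0]$ and $w(\infty)=1$, we have $\Re w>0$. The values $\hat y\cdot\zeta(z)$, $y\in\overline S$, fill the segment from $w$ to $1/w$. Hence $\zeta(z)\in T$ and $\theta(\zeta(z))=-|\arg w(z)|$. This angle tends to $-\pi/2$ as $z$ approaches a point of $(\alpha,\beta)$.

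The function $g(z):=F(\zeta(z))$ is holomorphic on the Riemann sphere minus $[\alpha,\beta]$, and $\Im g$ is bounded. By \eqref{eq:F} and the maximum principle for bounded harmonic functions, $\Im g\leq\kappa-\pi/2$ everywhere. At infinity, $\zeta=e_n$ and $\theta=0$, so $\Im g(\infty)\geq-\kappa$. Therefore $\kappa\geq\pi/4$, i.e., $s\leq1$.

If $s=1$, then $\Im g$ attains its maximum at infinity, so $g$ is constant. The first relation in \eqref{eq:F} gives $F(c\zeta)=F(\zeta)+\log c$ for $c$ near $1$ and $\zeta$ near $e_n$. With $\tau=1/z$, the identity $g(z)=g(\infty)$ therefore becomes
\[
\exp\big(2F(-\tau\xi,1)-2F(e_n)\big)=(1-\tau\alpha(\xi))(1-\tau\beta(\xi))\quad\text{for small }\tau.
\]
Comparing Taylor coefficients, $\alpha+\beta$ is a linear form and $\alpha\beta$ is a quadratic form in $\xi$. Then $(\beta-\alpha)^2$ is a positive definite quadratic form. So the support function $\beta$ of $S$ is a linear form plus the square root of a positive definite quadratic form. This means that $S$ is an ellipsoid.
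\end{proof}

\section{Lower Bounds for the Singular Exponents}

In this section we show that the bounds in Corollaries~\ref{cor:simplex} and \ref{cor:ellipsoid} are sharp. The system is now arbitrary.

\subsection{Simplicial cones}\label{sec:orthant}
Let $K=(0,\infty)^n$ with $n\geq2$. Write $d(x):=\min_jx_j$, $X_j:=x_j\partial_j$, and $x^z:=\prod_jx_j^{z_j}$ for $z\in\C^n$. Functions with zero Dirichlet data are extended by zero outside $K$.

\begin{lemma}\label{lem:conormal}
Let $u$ be a homogeneous solution belonging to a singular exponent. For every $\kappa<1/2$ and every multi-index $\beta$,
\[
|X^\beta u(x)|\lesssim x^{-\one/2}\,d(x)^{m+\kappa}\quad\forall~x\in K,\ |x|=1 .
\]
\end{lemma}
\begin{proof}
Since $\Re\sigma>0$, we have $u\in H^m_{\rm loc}(\R^n)$. The flow of $X_j$ preserves $K$. It transforms $L$ into constant coefficient operators of order $2m$ that depend smoothly on the flow parameter. Difference quotients along these flows and the Caccioppoli inequality therefore give $X^\beta u\in H^m_{\rm loc}(\R^n)$, by induction on $|\beta|$. Here one uses that $LX^\beta u$ is a sum of constant coefficient operators of order $2m$ applied to $X^{\beta'}u$ with $|\beta'|<|\beta|$. With $N_h:=\{x\in K: |x|<3,\ d(x)<h\}$, the Poincar\'e inequality yields
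\begin{equation}\label{eq:strip1}
\|X^\beta u\|_{L^2(N_h)}\lesssim h^m .
\end{equation}

Next we use the translation argument for symmetric problems (cf.\ \cite{Savare}). Let $\chi\in C_0^\infty(\R^n)$ equal $1$ on $B_3$, and put $v:=\chi u$ and $v_h:=v(\cdot-he_j)$. Then $Lv\in H^{1-m}(K)$, $v_h\in H_0^m(K)$ and $a(v_h,v_h)=a(v,v)$. Thus
\[
a(v-v_h,v-v_h)=2\Re a(v,v-v_h)\lesssim\|v-v_h\|_{m-1}\lesssim h .
\]
Since $v_h=0$ for $x_j<h$, the Poincar\'e inequality now gives
\begin{equation}\label{eq:strip2}
\|u\|_{L^2(N_h)}\lesssim h^{m+1/2}.
\end{equation}

For $|x|=1$, consider $\xi\mapsto u(e^{\xi_1}x_1,\dots,e^{\xi_n}x_n)$ on $(-1,1)^n$. By \eqref{eq:strip2} its $L^2$ norm is $O(x^{-\one/2}d(x)^{m+1/2})$. By \eqref{eq:strip1} each of its $H^k$ norms is $O(x^{-\one/2}d(x)^m)$. Interpolation with $k$ large and the Sobolev embedding finish the proof.
\end{proof}

\begin{theorem}\label{thm:orthant}
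Every singular exponent on a simplicial cone in $\R^n$, $n\geq2$, satisfies $\Re\sigma\geq s_n$.
\end{theorem}
\begin{proof}
Suppose that $u\neq0$ is a homogeneous solution on $(0,\infty)^n$ with exponent $\sigma=n\gamma+it$, where $0<(n-1)\gamma<1/2$. Let $\lambda:=\sigma+m-n/2$ be its degree. We shall test the equation with the Riemann--Liouville derivative $(\partial_1\cdots\partial_n)^{2\gamma}u$.

Let $b=(\gamma-\frac12)\one+\alpha$, where $\alpha\in[0,\infty)^n$ and $\sum\alpha_j=m$. Then $\sum b_j=\Re\lambda$. On the unit sphere we have $x^\alpha\geq d^m$ and $x^\one\gtrsim d^{n-1}$. So Lemma~\ref{lem:conormal}, with $(n-1)\gamma<\kappa<1/2$, gives
\[
|x^{-b}X^\beta u|\lesssim(d(x)/|x|)^{\kappa-(n-1)\gamma}\quad\forall~x\in K.
\]
Thus $x^{-b}u$ and all its $X$-derivatives decay exponentially in $\xi$ on the surface
\[
\Pi:=\{x=(e^{\xi_1},\dots,e^{\xi_n}):\ \xi_1+\dots+\xi_n=0\}.
\]
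This remains true for $b$ in a small convex neighborhood of the above simplex within $\{\sum b_j=\Re\lambda\}$. By Fourier inversion on $\Pi$ and homogeneity,
\[
u(x)=\int_{\sum\tau_j=t}\hat u(z)\,x^z\dd\tau,\qquad z=b+i\tau,
\]
for all such $b$. Here $\hat u$ is holomorphic on the corresponding tube in $\{\sum z_j=\lambda\}$ and decays rapidly in $\tau$. Define
\[
v(x):=\int_{\sum\tau_j=t}\hat u(z)\prod_{j=1}^n\frac{\Gamma(z_j+1)}{\Gamma(z_j+1-2\gamma)}\;x^{z-2\gamma\one}\dd\tau .
\]
The multiplier is holomorphic for $\Re z_j>-1$ and has polynomial growth. By Cauchy's theorem, $v$ does not depend on $b$. It is homogeneous of degree $\lambda-2n\gamma=-\bar\sigma+m-n/2$.

For a multi-index $\alpha$ with $|\alpha|=m$, use the contour $b=(\gamma-\frac12)\one+\alpha$ to compute $\partial^\alpha u$ and $\partial^\alpha v$. By $\Gamma(z+1)=z\Gamma(z)$, there is a rapidly decreasing tensor-valued function $W$ such that
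\[
\nabla^mu=\int W(\tau)\,x^{(\gamma-1/2)\one+i\tau}\dd\tau,\qquad
\nabla^mv=\int\mu(\tau)W(\tau)\,x^{(-\gamma-1/2)\one+i\tau}\dd\tau,
\]
where, by the reflection formula,
\[
\mu(\tau):=\prod_j\frac{\Gamma(\frac12+\gamma+i\tau_j)}{\Gamma(\frac12-\gamma+i\tau_j)}
=\prod_j\frac{|\Gamma(\frac12+\gamma+i\tau_j)|^2}{\pi}\cos\pi(\gamma-i\tau_j).
\]

For a function of degree $-n$, the integral over a flat cross-section is a fixed positive multiple of the integral over $\Pi$ with respect to $\xi$. Use $\chi(\xi/R)v$ as the test function in \eqref{eq:pencil}, where $\chi$ is a cutoff function equal to $1$ near $0$, extended from $\Pi$ with degree zero. For $|\alpha|=m$ and all $\beta$, the functions $x^{-\alpha}X^\beta v$ lie in $L^2(\Pi,\dd\xi)$. Hence the terms containing derivatives of the cutoff are $O(1/R)$. Letting $R\to\infty$ and applying Plancherel's theorem, we get
\begin{equation}\label{eq:plancherel}
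\int_{\sum\tau_j=t}\overline{\mu(\tau)}\;AW(\tau)\cdot\overline{W(\tau)}\dd\tau=0 .
\end{equation}

It remains to locate the values of $\mu$. We have $\mu\neq0$, and $\sum_j\psi(\tau_j)$ is an argument of $\mu$, where
\[
\psi(r):=\arctan(\tan\pi\gamma\,\tanh\pi r).
\]
The function $\psi$ is odd and increasing, and $|\psi|<\pi\gamma$. On $[0,\infty)$ it is concave, hence subadditive. Assume $t\geq0$; the other case is symmetric. If some $\tau_k$ is negative, the positive $\tau_j$ add up to at least $|\tau_k|$. By subadditivity, their contribution to the argument is at least $|\psi(\tau_k)|$. At most $n-2$ further terms are negative. In all cases, therefore,
\[
-(n-2)\pi\gamma\leq\sum_j\psi(\tau_j)\leq n\pi\gamma .
\]
This interval has length $2(n-1)\pi\gamma<\pi$. So the values of $\mu$ lie in an open half-plane bounded by a line through $0$. Then \eqref{eq:plancherel} forces $W=0$, a contradiction.
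\end{proof}

\subsection{Ellipsoidal cones}\label{sec:circular}

\begin{theorem}\label{thm:circular}
Every singular exponent on an ellipsoidal cone in $\R^n$, $n\geq3$, satisfies $\Re\sigma>1$.
\end{theorem}
\begin{proof}
We may take $S$ to be the unit ball. We first exclude exponents $\sigma=1+it$. A corresponding solution $u$ is smooth on $\overline K\setminus\{0\}$. Hence $u=q^mg$, where $q:=x_n^2-|x'|^2$ and $g$ is smooth there, of degree $1+it-m-n/2$. Let $\Box:=\partial_n^2-\Delta_{x'}$. Euler's identity gives
\[
v:=\Box u=4imt\,q^{m-1}g+q^m\Box g .
\]
Put $w:=A^{1/2}\nabla^mu$. We compute
\[
I:=(\nabla^mv,A\nabla^mu)_S=(\Box w,w)_S
\]
in two ways.

First integrate by parts $m$ times, using \eqref{eq:div} and $Lu=0$. The normal vector that appears on $\partial S$ is $(y,-1)=-\nabla q/2$. On $\partial S$, the derivatives of $v$ of order below $m-1$ vanish, and $\nabla^{m-1}v\otimes\nabla q=4it\,\nabla^mu$. Thus
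\begin{equation}\label{eq:I1}
I=-2it\,\|w\|_{L^2(\partial S)}^2 .
\end{equation}

Second, $w$ has degree $\mu:=1-n/2+it$. With $E:=y\cdot\nabla_y$, the section of $\Box w$ is
\[
(\mu-1-E)(\mu-E)w-\Delta_yw=\div_y(yEw-\nabla_yw)-2it\,Ew+\mu(\mu-1)w .
\]
The field $yEw-\nabla_yw$ has zero normal component on $\partial S$. Consequently
\begin{equation}\label{eq:I2}
I=\|\nabla_yw\|_0^2-\|Ew\|_0^2-2it\,(Ew,w)_S+\Big(\frac{n(n-2)}4-t^2-i(n-1)t\Big)\|w\|_0^2 .
\end{equation}

Since $2\Re(Ew,w)_S=\|w\|_{L^2(\partial S)}^2-(n-1)\|w\|_0^2$, equation \eqref{eq:I2} gives $\Im I=-t\|w\|^2_{L^2(\partial S)}$. If $t\neq0$, comparison with \eqref{eq:I1} shows that $\nabla^mu=0$ on $\partial K\setminus\{0\}$. Then each $\partial_ju$ has zero Dirichlet data and solves \eqref{eq:pencil} with $\sigma=it$. By coercivity $\nabla u=0$, so $u=0$. If $t=0$, then $I=0$. As $|Ew|\leq|\nabla_yw|$ and $n\geq3$, equation \eqref{eq:I2} gives $w=0$. Hence no system has an exponent on the line $\Re\sigma=1$.

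Next we exhibit one system on $\V$ without exponents in the strip $|\Re\sigma|\leq1$. Take $A$ to be the identity and $S$ to be a ball of small radius $r$ centered at $0$. For $\sigma$ in the strip and $t=\Im\sigma$, the Poincar\'e inequality and $|y|\leq r$ give
\[
\|\nabla^m_\sigma U-(\nabla_y,it)^{\otimes m}U\|_0\lesssim r\,\|(\nabla_y,it)^{\otimes m}U\|_0 ,
\]
uniformly in $t$. So $a_\sigma$ is coercive in the strip if $r$ is small. A linear change of variables transfers this to a system $A_0$ on the original cone.

Finally, consider the systems $(1-\tau)A_0+\tau A$ for $0\leq\tau\leq1$. By the first part and Section~\ref{sec:background}, none of them has an exponent on the boundary of the rectangle $0\leq\Re\sigma\leq1$, $|\Im\sigma|\leq t_0$, for any sufficiently large $t_0$. By the operator version of Rouch\'e's theorem \cite{GohbergSigal}, the total multiplicity of the exponents inside the rectangle is independent of $\tau$. It is zero for $\tau=0$, and hence for $\tau=1$.
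\end{proof}

Theorem~\ref{thm:cones} follows by combining Corollaries~\ref{cor:simplex} and \ref{cor:ellipsoid} with Theorems~\ref{thm:orthant} and \ref{thm:circular}.

\section{Regularity and Discretization on Polytopes}

In this section we deduce Theorem~\ref{thm:main} by standard arguments from the theory of corner singularities (cf.\ \cite{Dauge,MR}), and apply it to finite element methods.

\subsection{Singular solutions with smooth loads}

\begin{lemma}\label{lem:load}
Let $\Omega$ be a bounded convex domain that coincides with $K$ near $0$, and let $\sigma$ be a singular exponent of a system on $K$. Then there is $f\in C_0^\infty(\Omega;\V)$ such that the solution of \eqref{eq:problem} satisfies
\begin{equation}\label{eq:lower}
\|\nabla^mu\|_{L^2(\Omega\cap B_r)}\gtrsim r^{\Re\sigma}\quad\text{for all small }r>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $u^*\neq0$ be a homogeneous solution with exponent $-\bar\sigma$. Let $\chi$ be a cutoff function equal to $1$ near $0$ and supported in a ball where $\Omega$ and $K$ agree. Then $L(\chi u^*)\in H^{1-m}(\Omega)$. Let $z_0\in H_0^m(\Omega;\V)$ solve $Lz_0=L(\chi u^*)$, and put $z:=\chi u^*-z_0$. We have $Lz=0$ in $\Omega$. Also $z\neq0$, because $u^*$ has infinite energy near $0$. Choose $f\in C_0^\infty(\Omega;\V)$ with $(f,z)\neq0$.

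Let $\eta_r:=\eta(\cdot/r)$, where $\eta$ is real and smooth, vanishes on $B_{1/2}$ and equals $1$ outside $B_1$. For small $r$ we have $a(u,\eta_rz)=(f,z)$ and $a(\eta_ru,z)=0$. The two integrands agree outside $Q_r:=\Omega\cap(B_r\setminus B_{r/2})$. By the Poincar\'e inequality on $Q_r$,
\[
|(f,z)|\lesssim\|\nabla^mu\|_{L^2(Q_r)}\|\nabla^mz\|_{L^2(Q_r)}\lesssim r^{-\Re\sigma}\|\nabla^mu\|_{L^2(Q_r)}.\qedhere
\]
\end{proof}

\subsection{Regularity on simple polytopes}

\begin{lemma}\label{lem:decay}
Let $K'=\R^j\times K$, where $0\leq j\leq n-2$ and $K\subset\R^{n-j}$ is simplicial. Suppose $u\in H^m(K'\cap B_1)$ solves $Lu=0$ and has zero Dirichlet data on $\partial K'\cap B_1$. For $s<s_n$, with a constant independent of $u$,
\[
\|\nabla^mu\|_{L^2(K'\cap B_r)}\lesssim r^{j/2+s}\|\nabla^mu\|_{L^2(K'\cap B_1)}\quad\forall~0<r\leq1.
\]
\end{lemma}
\begin{proof}
These solutions form a Hilbert space with norm $\|\nabla^mu\|_{L^2(K'\cap B_1)}$. The dilations $\Lambda_ru:=r^{n/2-m}u(r\,\cdot)$ form a strongly continuous semigroup of contractions on it. The left-hand side of the estimate is the norm of $\Lambda_ru$. By the Caccioppoli inequality and Rellich's theorem, $\Lambda_{1/2}$ is compact. By the spectral radius formula, it suffices to show that its eigenvalues have modulus at most $2^{-j/2-s_n}$.

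The eigenspace of a nonzero eigenvalue is finite-dimensional and invariant under the semigroup. So it contains some $u\neq0$ with $\Lambda_ru=r^\sigma u$ for all $r$, and the eigenvalue is $2^{-\sigma}$. Extend $u$ homogeneously to $K'$.

By difference quotients, the derivatives $\partial^\beta u$ along $\R^j$ are again homogeneous solutions with zero Dirichlet data and locally finite energy. Hence they vanish for $|\beta|\geq\Re\sigma$. A nonzero one of maximal order is constant along $\R^j$. It is therefore a homogeneous solution on $K$ of the system obtained by dropping the derivatives along $\R^j$, with singular exponent $\sigma-|\beta|-j/2$. Theorem~\ref{thm:orthant} gives $\Re\sigma\geq j/2+s_{n-j}\geq j/2+s_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the negative assertions. Place a vertex of $\Omega$ at $0$, and let $K$ be its cone. If $u\in H^{m+s}(\Omega)$ with $0\leq s\leq1$, the Sobolev embedding and H\"older's inequality give $\|\nabla^mu\|_{L^2(\Omega\cap B_r)}\lesssim r^s$. This contradicts \eqref{eq:lower} when $\Re\sigma<s$.

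The cross-section of $K$ is a polytope of dimension at least two, so it is not an ellipsoid. Hence $s(K)<1$, which proves (a). If $\Omega$ is simple, then $s(K)=s_n$, which proves the second assertion of (b).

For (c), note that $f$ vanishes near $0$. The Caccioppoli and Poincar\'e inequalities give
\[
\|\nabla^mu\|_{L^2(\Omega\cap B_r)}\lesssim r^{n/2-1}\|\nabla^{m-1}u\|_{L^\infty(\Omega)} .
\]
For $n\geq4$ we have $s_n<1\leq n/2-1$. Choosing $\Re\sigma<1$ in \eqref{eq:lower} proves (c).

It remains to prove the estimate in (b). Fix $0<s<s'<s_n$. Write $f=\div^{m-1}g$ with $\|g\|_0\lesssim\|f\|_{1-m}$, and normalize $\|g\|_0=1$. The constants below are independent of $f$. Let $\Sigma_j$ be the union of the closed faces of dimension at most $j$, and set
\[
E_j(r):=\int_{\Omega\cap\{\operatorname{dist}(x,\Sigma_j)<r\}}|\nabla^mu|^2\dd x,\qquad E_{-1}:=0 .
\]
There is $C_0$ with the following property for small $r$. If $z\in\Sigma_j$ and $\operatorname{dist}(z,\Sigma_{j-1})\geq C_0r$, where $0\leq j\leq n-2$, then in $B_r(z)$ the polytope agrees, up to a rigid motion, with one of finitely many cones as in Lemma~\ref{lem:decay}. Take a maximal $r/4$-separated set of such points $z$. The balls $B_r(z)$ have bounded overlap.

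In each ball write $u=u_0+u_1$, where $u_1\in H_0^m(\Omega\cap B_r(z))$ solves $Lu_1=f$. Then $\|\nabla^mu_1\|_0\lesssim r\|g\|_{L^2(\Omega\cap B_r(z))}$. For $\vartheta\leq1/4$, cover the $\vartheta r$-neighborhood of $\Sigma_j\cap \overline{B_{r/4}(z)}$ by $O(\vartheta^{-j})$ balls of radius $2\vartheta r$ centered in that set. Apply Lemma~\ref{lem:decay}, rescaled, to $u_0$ on each of them. Summing, we obtain
\[
E_j(\vartheta r)\leq C\vartheta^{2s'}E_j(r)+Cr^2+E_{j-1}((C_0+1)r),
\]
with $C$ independent of $\vartheta$. Fix $\vartheta$ such that $C\vartheta^{2s'}\leq\vartheta^{2s}/2$. Iteration in $r$ and induction on $j$ give $E_{n-2}(r)\lesssim r^{2s}$.

Let $\varrho:=\operatorname{dist}(\cdot,\Sigma_{n-2})$. On a ball centered at $x$ whose radius is a small multiple of $\varrho(x)$, the boundary is flat or absent. Summing the interior and half-space $H^{m+1}$ estimates over the dyadic layers of $\varrho$ yields
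\[
\int_{\Omega\cap\{\varrho>r\}}|\nabla^{m+1}u|^2\dd x\lesssim r^{2s-2}.
\]
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Then $w_r:=\chi(\varrho/r)\nabla^mu$ satisfies $\|\nabla^mu-w_r\|_0+r\|w_r\|_1\lesssim r^s$. So $\nabla^mu$ is bounded in the interpolation space $(L^2(\Omega),H^1(\Omega))_{s,\infty}$, which embeds in $H^{s''}(\Omega)$ for every $s''<s$. Since $s<s_n$ was arbitrary, (b) follows.
\end{proof}

\begin{remark}
The construction does not bound the number of unknowns or the condition number of $A$. It makes no claim about particular systems such as linear elasticity, or about scalar operators of higher order. We also leave open the endpoint $s=s_n$ in Theorem~\ref{thm:main}(b), and whether simplicial cones minimize $s(K)$.
\end{remark}

\subsection{Discretization}
Let $m=1$, and let $\Omega\subset\R^n$, $n\geq3$, be a bounded convex polytope. For $0<h\leq h_0$, let $V_h\subset H_0^1(\Omega;\V)$ be the Lagrange finite element space of a fixed degree on a shape-regular, quasi-uniform mesh. The element diameters are at most $h$ and comparable to $h$. Let $P_h$ be the $a$-orthogonal projection onto $V_h$. The estimate
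\begin{equation}\label{eq:duality}
\|v-P_hv\|_0\leq Ch^\delta|v-P_hv|_1\quad\forall~v\in H_0^1(\Omega;\V),\ 0<h\leq h_0,
\end{equation}
is the analogue, for a general system, of the assumption made in \cite[Section 4]{ChenHuang} for particular planar problems.

\begin{corollary}
On every such $\Omega$ there is a system for which \eqref{eq:duality} fails with $\delta=1$. If $\Omega$ is simple, then \eqref{eq:duality} holds for every system when $\delta<s_n$, and fails for some system when $\delta>s_n$. In particular, the critical value on the three-dimensional cube is $\delta=3/4$.
\end{corollary}
\begin{proof}
The positive assertion follows from Theorem~\ref{thm:main}(b) by the Aubin--Nitsche argument.

For the negative ones we may assume $\delta\leq1$. Take a system with a singular exponent satisfying $\Re\sigma<\delta$ at a vertex $0$, and let $f$ and $u$ be as in Lemma~\ref{lem:load}. Suppose \eqref{eq:duality} holds. Since $a(u-P_hu,u-P_hu)=(f,u-P_hu)$, we get $|u-P_hu|_1\lesssim h^\delta$.

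Put $e(r):=\|\nabla u\|_{L^2(\Omega\cap B_r)}$. For small $\vartheta$, the ball $B_{\vartheta h}$ meets only elements that contain the vertex. The inverse inequality for $\nabla P_hu$ on these elements gives
\[
e(\vartheta h)\leq C\vartheta^{n/2}e(h)+Ch^\delta,
\]
with $C$ independent of $\vartheta$. As $\delta<n/2$, iteration with a small fixed $\vartheta$ yields $e(r)\lesssim r^\delta$. This contradicts \eqref{eq:lower}.
\end{proof}

\end{document}
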